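\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\ddbar}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\vp}{\varphi}
\newcommand{\G}{\mathcal{G}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}

\title{Regularity of bounded solutions of degenerate complex Hessian equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a bounded weak solution of a complex Hessian equation in a big cohomology class is smooth on the ample locus. The proof rests on a weighted second order estimate for the associated flow.
\end{abstract}

\maketitle

\section{Introduction}
Throughout, $(M,\omega)$ is a connected compact K\"ahler manifold of dimension $n$, and $\chi$ is a smooth closed real $(1,1)$-form. We prove the following regularity theorem.

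\begin{theorem}\label{thm:main}
Assume that the class $[\chi]$ is big. Let $2\leq m\leq n$ and let $F:\mathbf{R}\times M\to\mathbf{R}$ be smooth. Then every bounded $(\chi,m)$-subharmonic function $\vp$ which satisfies
\[ (\chi+\ddbar\vp)^m\wedge\omega^{n-m}=e^{F(\vp,z)}\omega^n \]
in the potential theoretic sense \cite{DK14,LN,KN} is smooth on the ample locus of $[\chi]$.
\end{theorem}

The basic example is a semipositive form $\chi$ with $\int_M\chi^n>0$, and a suitably normalised $F=F(z)$. Bounded solutions are then supplied by the uniform estimates of Guo-Phong-Tong-Wang \cite{GPTW} and Guedj-Lu \cite{GL}. For $m=n$ their smoothness on the ample locus is a basic fact about singular K\"ahler-Einstein metrics (see Yau \cite{Yau}, Tsuji \cite{Ts} and \cite{EGZ,BEGZ}). For $1<m<n$ smooth solutions were obtained in the nondegenerate case by Dinew-Ko\l odziej \cite{DK17} and Sz\'ekelyhidi \cite{Sz}, but as far as we know the degenerate case has remained open. Note that we assume neither that $\chi$ is semipositive nor that $F$ is monotone in $\vp$.

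The obstacle for $m<n$ lies in the gradient estimate. When $m=n$ one bounds the Laplacian directly, with a weight $e^{B\rho}$, where $\chi+\ddbar\rho$ is a K\"ahler current. When $m<n$ one has instead the estimate of Hou-Ma-Wu \cite{HMW},
\[ \sup_M|\ddbar\vp|\leq C\big(1+\sup_M|\nabla\vp|^2\big), \]
and the gradient is bounded by a blow-up argument \cite{DK17}. In the degenerate case the blow-up argument needs this inequality with exactly the same weight on both sides. Inserting the weight creates errors of size $|\nabla\rho|^2$ times the trace of the linearised operator, while the K\"ahler current only gives a bounded multiple of that trace. Our main point is that these errors can be removed. Those coming from the gradient term complete a square. Those coming from third derivatives carry a small factor, which we keep track of.

The method applies to other equations as well. Let $\Gamma\neq\mathbf{R}^n$ be an open symmetric convex cone containing the positive orthant. Let $f:\Gamma\to(0,\infty)$ be smooth, symmetric, concave and homogeneous of degree one, with partial derivatives $f_i>0$ and with $f\to0$ at $\partial\Gamma$. Assume that for some $C,N\geq1$
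\begin{equation}\label{eq:structure}
|\lambda|\leq C\Big(\sum_i f_i(\lambda)\Big)^N\quad\text{whenever } f(\lambda)=1.
\end{equation}
We call a real $(1,1)$-form $\alpha$ \emph{admissible} if its eigenvalues $\lambda$ with respect to $\omega$ lie in $\Gamma$, and then we write $f(\alpha)=f(\lambda)$.

The Hessian equation corresponds to $f=S_m^{1/m}$, where $S_k=\sigma_k/\binom nk$. If $S_m=1$ then $\sum f_i=S_{m-1}$ and $|\lambda|\leq nS_1\leq nS_{m-1}^{m-1}$, by $\sigma_2>0$ and Newton's inequalities, so \eqref{eq:structure} holds. Another example is the geometric mean of the sums $\mu_I=\sum_{i\in I}\lambda_i$ with $|I|=p<n$. When $f=1$, the sum $\sum f_i$ is a multiple of $\sum\mu_I^{-1}$, a power of which bounds every $\mu_I$ and hence $|\lambda|$. For $p=n-1$ this is the equation solved by Tosatti-Weinkove \cite{TW}.

Let $Z\subset M$ be a proper analytic subset and $U=M\setminus Z$. A \emph{barrier} is a smooth function $\rho:U\to(-\infty,-1]$, tending to $-\infty$ at $Z$, such that for some $\delta,C>0$
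\[ \chi+\ddbar\rho-\delta\omega\ \text{ is admissible},\qquad |\nabla\rho|+|\nabla^2\rho|\leq e^{-C\rho}. \]
We also let the right hand side have zeros and poles along $Z$. Precisely, we allow smooth functions $F(s,z)$ on $\mathbf{R}\times U$ such that, for $s$ in any bounded interval,
\begin{equation}\label{eq:F}
|\partial_sF|\leq C,\qquad |F|\leq C|\rho|,\qquad |DF|+|D^2F|\leq e^{-C\rho}.
\end{equation}
Here $D$ is the derivative in $(s,z)$.

\begin{theorem}\label{thm:general}
Assume that there is a barrier on $U$ and that $F$ satisfies \eqref{eq:F}. Let $\vp$ be a bounded solution on $U$ of
\begin{equation}\label{eq:elliptic}
f(\chi+\ddbar\vp)=e^{F(\vp,z)},
\end{equation}
either as a continuous viscosity solution or, when $f=S_m^{1/m}$, in the potential theoretic sense. Then $\vp$ is smooth on $U$.
\end{theorem}

The boundedness of $\vp$ enters both of our main estimates, and we do not treat unbounded solutions.

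Since $F$ need not be monotone, solutions of \eqref{eq:elliptic} need not be unique, and it is not clear that they are limits of smooth solutions of nearby elliptic equations. We deal with this by the technique of Sz\'ekelyhidi-Tosatti \cite{SzT}, who treated $m=n$ and $\chi=\omega$ using a construction of Song-Tian \cite{SoT}: one shows that a flow starting from $\vp$ is both smoothing and stationary. For earlier work on Hessian flows see Phong-T\^o \cite{PT} and Sun \cite{Sun}.

Section \ref{sec:estimates} contains the weighted estimates for smooth solutions of the flow. In Section \ref{sec:proof} we approximate $\vp$ by admissible initial data and deduce both theorems.

\section{Estimates for the parabolic equation}\label{sec:estimates}
Let $u$ be a smooth solution on $[0,T]\times M$, with $T\leq1$, of
\begin{equation}\label{eq:flow}
\dot u=\log f(\alpha)-F(u,z),\qquad \alpha=\theta+\ddbar u\ \text{ admissible}.
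\end{equation}
In this section $F$ is smooth on $\mathbf{R}\times M$, and $\theta$ is a smooth real $(1,1)$-form on $M$ which need not be closed. Let $\rho:U\to(-\infty,-1]$ be smooth and tend to $-\infty$ at $Z$, where $Z$ may be empty. Fix $\delta>0$ and $C_0\geq1$, and put $P=e^{-C_0\rho}\geq1$. We assume that
\begin{equation}\label{eq:A1}
|u|,\ |\dot u|,\ |\theta|\leq C_0\ \text{ on }M,\qquad \theta+\ddbar\rho-\delta\omega\ \text{ is admissible on }U,
\end{equation}
and that on $U$, for $|s|\leq C_0$,
\begin{equation}\label{eq:A2}
|\nabla\rho|,\ |\nabla\theta|,\ |\nabla^2\theta|,\ e^{|F|},\ |DF|,\ |D^2F|\leq P.
\end{equation}

\begin{proposition}\label{prop:flow}
There are constants $B,C$, depending only on $M,\omega,f,\delta$ and $C_0$, such that
\begin{equation}\label{eq:bounds}
|\nabla u|^2+|\ddbar u|\leq Ct^{-N}e^{-B\rho}\quad\text{on }(0,T]\times U.
\end{equation}
For $\tau>0$ and compact $E\subset U$, every derivative of $u$ is bounded on $[\tau,T]\times E$. These bounds depend in addition on $\tau$, $E$, $\rho$ and on bounds for the derivatives of $\theta$ and $F$ near $E$.
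\end{proposition}

The test function below is a weighted form of the one in \cite{HMW}, which goes back to Chou-Wang \cite{CW}. The weight is that of Tsuji \cite{Ts}, and our use of the pure second derivatives $u_{ki}$ is related to B\l ocki's gradient estimate \cite{Bl}. The blow-up argument follows \cite{DK17,Sz}.

We compute at a point in normal coordinates for $\omega=\sqrt{-1}g_{i\bar j}dz^i\wedge d\bar z^j$, chosen so that $\alpha$ is diagonal with eigenvalues $\lambda_1\geq\dots\geq\lambda_n$. Indices on functions and tensors denote covariant derivatives, and $|\nabla u|^2=\sum|u_i|^2$. The linearisation of $\log f$ is then
\[ Lh=\sum_iG_ih_{i\bar i},\qquad G_i=\frac{f_i}{f},\qquad 0<G_1\leq\dots\leq G_n,\qquad \sum_iG_i\lambda_i=1. \]
Write $\G=\sum G_i$. Admissible forms have positive trace, so $\lambda_1>0$ and $|\lambda_i|\leq n\lambda_1$. Concavity and homogeneity give $f(\alpha+\beta)\geq f(\alpha)+f(\beta)$ for admissible $\beta$, and so $\sum G_i\beta_{i\bar i}\geq0$. Thus \eqref{eq:A1} implies
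\begin{equation}\label{eq:sub}
L(\rho-u)\geq\delta\G-1,\qquad L\rho\geq-C\G,\qquad |Lu|\leq1+C\G.
\end{equation}
Finally $f(\alpha)=e^{\dot u+F}\leq CP$, so applying \eqref{eq:structure} to $\lambda/f(\lambda)$ we get
\begin{equation}\label{eq:trace}
\lambda_1\leq CP^{N+1}\G^N.
\end{equation}

\begin{lemma}\label{lem:c2}
There are $B\geq2C_0$ and $C$, depending only on $M,\omega,f,\delta,C_0$, such that the weight $W=t^Ne^{B\rho}$ satisfies
\[ \sup W\lambda_1\leq CK,\qquad\text{where } K=1+\sup W|\nabla u|^2. \]
Both suprema are over $(0,T]\times U$.
\end{lemma}

\begin{proof}
Since $\rho\leq-1$, every sufficiently large $B$ satisfies
\begin{equation}\label{eq:B}
B\geq2C_0,\qquad B^2P^{2N+4}e^{B\rho}\leq1.
\end{equation}
Set $\kappa=W/K$ and $Q=\kappa|\nabla u|^2\in[0,1]$. For $0<\epsilon\leq1/8$ let $\phi(Q)=-\epsilon\log(2-Q)$, so that
\[ \epsilon/2\leq\phi'\leq\epsilon,\qquad \phi''\geq3(\phi')^2. \]
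We will fix $\epsilon$ and $B$ below. Until then $C$ is independent of them. The function
\[ H=\log\lambda_1+N\log t+B(\rho-u)+\tfrac12u^2+\phi(Q) \]
tends to $-\infty$ at $t=0$ and at $Z$, so it has a maximum in $(0,T]\times U$. As $u$ is bounded, it is enough to bound
\[ \Lambda=\k\lambda_1 \]
at the maximum point. All computations take place there, and we may assume $\Lambda\geq1$. Then \eqref{eq:B} and \eqref{eq:trace} give
\begin{equation}\label{eq:large}
|\nabla u|^2\leq\lambda_1,\qquad P^{2N+4}\leq\kappa^{-1}\leq\lambda_1,\qquad P\leq C\G.
\end{equation}

We begin with the gradient term. Differentiating \eqref{eq:flow} gives
\[ \sum_iG_i(u_{i\bar ik}+\theta_{i\bar ik})=\dot u_k+(\partial_sF)u_k+F_k. \]
After commuting derivatives and using $P\leq C\G$, we obtain
\[ (L-\partial_t)|\nabla u|^2\geq\sum_{i,k}G_i\big(|u_{ki}|^2+|u_{k\bar i}|^2\big)-C\G\big(|\nabla u|^2+P|\nabla u|\big). \]
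Now $\kappa_i=B\kappa\rho_i$ and $\kappa P|\nabla u|\leq P\sqrt\kappa\leq1$. In the product rule for $Q$, the term $B^2|\rho_i|^2Q$ and one of the two cross terms complete a square:
\[
\begin{aligned}
(L-\partial_t)Q\geq{}&\kappa\sum_{i,k}G_i\big(|u_{ki}+B\rho_iu_k|^2+|u_{k\bar i}|^2\big)
+2B\kappa\,\mathrm{Re}\sum_{i,k}G_i\rho_{\bar i}u_ku_{i\bar k}\\
&+Q\Big(BL\rho-\frac Nt\Big)-C\G.
\end{aligned}
\]
Since $u_{i\bar k}=\lambda_i\delta_{ik}-\theta_{i\bar k}$, we have $\sum_k|u_{k\bar i}|^2\geq\frac34\lambda_i^2-C$. Using $B^2P^2\kappa\leq1$ we also have
\[ 2B\kappa\Big|\rho_{\bar i}\sum_ku_ku_{i\bar k}\Big|
\leq2B\kappa P|u_i||\lambda_i|+CB\kappa P|\nabla u|
\leq\frac\kappa4\lambda_i^2+4|u_i|^2+C. \]
Together with \eqref{eq:sub} this shows
\begin{equation}\label{eq:Q}
(L-\partial_t)Q\geq\frac\kappa2\sum_iG_i\lambda_i^2-4\sum_iG_i|u_i|^2-CB\G-\frac Nt.
\end{equation}

Next we turn to the largest eigenvalue. The locally defined smooth function $\tilde\lambda=\alpha_{1\bar1}/g_{1\bar1}$ is at most $\lambda_1$, with equality at our point. So we may replace $\lambda_1$ by $\tilde\lambda$ in $H$. Apply $\nabla_{\bar1}\nabla_1$ to \eqref{eq:flow}. The standard formula for the second derivative of a symmetric function of the eigenvalues, and the concavity of $\log f$, give
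\[ \sum_iG_i\alpha_{i\bar i1\bar1}-\dot u_{1\bar1}\geq
\sum_{\lambda_i<\lambda_1}\frac{G_i-G_1}{\lambda_1-\lambda_i}|\alpha_{i\bar11}|^2-CP\big(1+|\nabla u|^2+\lambda_1\big). \]
Since $\omega$ is K\"ahler and $P\leq\lambda_1$,
\[ \tilde\lambda_{i\bar i}=\alpha_{i\bar i1\bar1}+O(\lambda_1),\qquad \alpha_{i\bar11}=\alpha_{1\bar1i}+O(P). \]
Define
\[ X_i=\frac{\alpha_{1\bar1i}}{\lambda_1},\qquad c_i=\frac{1-G_1/G_i}{1+|\lambda_i|/\lambda_1}\in[0,1], \]
and note that $c_i=0$ if $\lambda_i=\lambda_1$. From $\lambda_1-\lambda_i\leq\lambda_1+|\lambda_i|$ and \eqref{eq:large} we find
\[ (L-\partial_t)\log\tilde\lambda\geq\sum_iG_i\Big(c_i\frac{|\alpha_{i\bar11}|^2}{\lambda_1^2}-|X_i|^2\Big)-C\G. \]
By Young's inequality,
\[ \frac{|\alpha_{i\bar11}|^2}{\lambda_1^2}\geq(1-\lambda_1^{-1})|X_i|^2-\frac{CP^2}{\lambda_1}\geq(1-\lambda_1^{-1})|X_i|^2-C. \]
With $d_i=1-c_i(1-\lambda_1^{-1})$ we therefore have
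\begin{equation}\label{eq:lambda}
(L-\partial_t)\log\tilde\lambda\geq-\sum_id_iG_i|X_i|^2-C\G,
\end{equation}
where
\begin{equation}\label{eq:d}
0\leq d_i\leq1,\qquad d_i\leq\frac{G_1}{G_i}+\frac{|\lambda_i|+1}{\lambda_1}.
\end{equation}

We now use the maximum principle. From $\nabla H=0$ we get $X_i=-B\rho_i+(B-u)u_i-\phi'Q_i$, and so
\[ |X_i|^2\leq12B^2Y_i+3(\phi')^2|Q_i|^2,\qquad Y_i=P^2+|u_i|^2. \]
In $(L-\partial_t)H$ the terms containing $|Q_i|^2$ are absorbed by $\phi''\sum G_i|Q_i|^2$. By \eqref{eq:sub},
\[ (L-\partial_t)\big(B(\rho-u)+\tfrac12u^2\big)\geq(B\delta-C)\G-CB+\sum_iG_i|u_i|^2. \]
Combining this with \eqref{eq:Q}, \eqref{eq:lambda} and $(L-\partial_t)H\leq0$, we arrive at
\[ (B\delta-C\epsilon B-C)\G+\frac12\sum_iG_i|u_i|^2+\frac{\epsilon\kappa}4\sum_iG_i\lambda_i^2
\leq12B^2\sum_id_iG_iY_i+CB+\frac{2N}t. \]
Fix $\epsilon$ with $C\epsilon\leq\delta/2$. Then fix $B$ satisfying \eqref{eq:B} and $B\delta/2-C\geq1$. From here on $C$ may depend on these choices. We have shown that
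\begin{equation}\label{eq:main}
\mathcal{E}:=\sum_iG_i\big(1+|u_i|^2+\kappa\lambda_i^2\big)\leq C\sum_id_iG_iY_i+\frac Ct.
\end{equation}

It remains to use \eqref{eq:d}. Since $\kappa P^4\leq1$ and $\kappa|u_i|^2\leq1$, we have $\kappa Y_i\leq2$ and $\kappa Y_i^2\leq2+2|u_i|^2$. Hence
\[ G_1Y_i\leq\frac{2G_1}\kappa=\frac2{\Lambda^2}\,\kappa G_1\lambda_1^2, \]
and
\[ \frac{|\lambda_i|+1}{\lambda_1}Y_i=\frac{\kappa|\lambda_i|Y_i+\kappa Y_i}\Lambda
\leq\frac{\kappa\lambda_i^2+2|u_i|^2+4}\Lambda. \]
So $\sum d_iG_iY_i\leq C\mathcal{E}/\Lambda$. By \eqref{eq:main}, either $\Lambda\leq C$, or $\G\leq\mathcal{E}\leq C/t$. In the second case \eqref{eq:trace} and \eqref{eq:B} give
\[ \Lambda\leq t^Ne^{B\rho}\lambda_1\leq CP^{N+1}e^{B\rho}\leq C. \qedhere \]
\end{proof}

For the gradient estimate we need the Liouville theorem of \cite[Section 5]{Sz}, which for Hessian equations is due to \cite{DK17}. Let $w:\mathbf{C}^n\to\mathbf{R}$ be bounded and Lipschitz. Assume that for every $C^2$ function $q$, the eigenvalues of $(q_{i\bar j})$ lie in $\overline\Gamma$ at each local maximum of $w-q$, and outside $\Gamma$ at each local minimum. Then $w$ is constant.

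\begin{lemma}\label{lem:c1}
The number $K$ in Lemma \ref{lem:c2} is bounded in terms of $M,\omega,f,\delta$ and $C_0$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of data and solutions $u_k$, satisfying our assumptions with the same constants, for which $K_k\to\infty$. Let $W|\nabla u_k|^2$ attain its maximum at $(t_k,x_k)$, and put $R_k=|\nabla u_k|(t_k,x_k)$ and $P_k=P(x_k)$. As $W\leq P^{-2}$,
\begin{equation}\label{eq:R}
R_k^2=\frac{K_k-1}{W(t_k,x_k)}\geq(K_k-1)P_k^2.
\end{equation}
By \eqref{eq:A2} the function $1/P$, extended by zero on $Z$, is uniformly Lipschitz. So for a fixed $c>0$ the ball of radius $c/P_k$ about $x_k$ lies in $U$, and on it $P_k/2\leq P\leq2P_k$. On this ball $W(t_k,\cdot)$ is comparable to $W(t_k,x_k)$. Lemma \ref{lem:c2} then gives, at time $t_k$,
\[ |\nabla u_k|\leq CR_k,\qquad |\ddbar u_k|\leq CR_k^2. \]

Take holomorphic charts of uniform size centred at $x_k$, in which $\omega$ is Euclidean at the origin, and set $w_k(z)=u_k(t_k,z/R_k)$. By \eqref{eq:R} the rescaled balls exhaust $\mathbf{C}^n$. The functions $w_k$, their gradients and their complex Hessians are uniformly bounded there. By the linear $W^{2,p}$ estimates, a subsequence converges in $C^1_{loc}$ to a bounded Lipschitz function $w$ with $|\nabla w(0)|=1$.

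The rescaled metrics converge to the Euclidean one. With respect to them, $\ddbar w_k$ differs by $O(R_k^{-2})$ from an admissible form on which $f$ is at most $CP_k/R_k^2$, and this tends to zero by \eqref{eq:R}. A strict local maximum or minimum of $w-q$ is a limit of such extrema of $w_k-q$. At a maximum it follows that $\ddbar q$ has eigenvalues in $\overline\Gamma$. At a minimum they cannot lie in $\Gamma$, because $f$ is increasing and positive there. Any local extremum can be made strict by adding a quartic term to $q$. So the Liouville theorem shows that $w$ is constant, which is a contradiction.
\end{proof}

The two lemmas prove \eqref{eq:bounds}. Near $E$, and for $t\geq\tau/2$, the eigenvalues of $\alpha$ are now bounded and $f(\alpha)$ has a positive lower bound. They therefore stay in a compact subset of $\Gamma$, and the equation
\begin{equation}\label{eq:udot}
(\partial_t-L)\dot u=-(\partial_sF)\dot u
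\end{equation}
is uniformly parabolic. The Krylov-Safonov theorem gives a H\"older bound for $\dot u$. On each time slice, $u$ then solves a concave uniformly elliptic equation with H\"older right hand side, and has bounded Laplacian. Under these conditions the Evans-Krylov type theorem of \cite{TWWY} gives an interior $C^{2,\gamma}$ bound. Interpolating with the bound for $\dot u$ shows that $\ddbar u$ is also H\"older in time. Parabolic Schauder theory now bounds all higher derivatives, and Proposition \ref{prop:flow} is proved.

With $Z=\emptyset$ the proposition also yields the existence results for smooth data that we need (compare \cite{Sz,PT}).

\begin{lemma}\label{lem:exist}
Let $\psi\in C^\infty(M)$ be such that $\theta+\ddbar\psi$ is admissible, and let $\ell>0$.
\begin{enumerate}
\item[(a)] If $|\partial_sF|\leq\ell$, then \eqref{eq:flow} has a smooth solution on $[0,1]\times M$ with $u(0)=\psi$, and $|\dot u|\leq e^\ell\sup_M|\dot u(0)|$.
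\item[(b)] For every $h\in C^\infty(M)$ the equation $\log f(\theta+\ddbar v)=\ell v+h$ has a smooth admissible solution.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Proposition \ref{prop:flow} with $\rho=\psi-\sup\psi-1$.

In (a) a solution exists for a short time by parabolicity. The maximum principle for \eqref{eq:udot} gives the stated bound for $\dot u$, and hence a bound for $u$. The proposition then lets us continue the solution up to $t=1$.

In (b) we join $\log f(\theta+\ddbar\psi)-\ell\psi$ to $h$ by a line segment and use the continuity method. Openness holds because $L-\ell$ is invertible. The maximum principle bounds $v-\psi$, and closedness follows by viewing $v$ as a stationary solution of \eqref{eq:flow}.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:general}}\label{sec:proof}
Let us first reduce Theorem \ref{thm:main} to Theorem \ref{thm:general}. Fix a point of the ample locus. By Demailly's regularisation and resolution of singularities (see \cite{DP,Bo}), there is an analytic set $Z$ avoiding this point, a modification $\pi:\tilde M\to M$ which is an isomorphism over $M\setminus Z$, and a K\"ahler current $\chi+\ddbar\rho$, such that
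\[ \rho\circ\pi-\sum_ia_i\log|s_i|^2 \]
is smooth. Here $a_i>0$, and the sections $s_i$ define the components of the divisor $\pi^{-1}(Z)$. The Jacobian of $\pi$ vanishes only on this divisor, so the derivatives of $\rho$ are bounded by negative powers of $\prod|s_i|$. After subtracting a constant, $\rho$ is therefore a barrier. Theorem \ref{thm:general} now applies with $f=S_m^{1/m}$ and with $F/m$ in place of $F$.

From now on we work under the hypotheses of Theorem \ref{thm:general}. Changing $F$ for $s$ outside a bounded interval containing the range of $\vp$, we may assume that \eqref{eq:F} holds uniformly in $s\in\mathbf{R}$. Fix $\ell\geq1$ with $|\partial_sF|\leq\ell$.

Being a viscosity solution means that the following hold for all $x\in U$ and all smooth $q$ defined near $x$.
\begin{enumerate}
\item[(V1)] If $\vp-q$ has a local maximum at $x$, then $\chi+\ddbar q$ is admissible at $x$, and $f(\chi+\ddbar q)\geq e^{F(\vp(x),x)}$ there.
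\item[(V2)] If $\vp-q$ has a local minimum at $x$ and $\chi+\ddbar q$ is admissible at $x$, then $f(\chi+\ddbar q)\leq e^{F(\vp(x),x)}$ there.
\end{enumerate}
In the potential theoretic case the equation reads $H_m(\vp)=e^{mF(\vp,z)}\omega^n$, where $H_m(a)=(\chi+\ddbar a)^m\wedge\omega^{n-m}$, and at first $\vp$ is only upper semicontinuous. We then use the comparison principle (see \cite{DK14,LN,KN}). It says that if $a,b$ are locally bounded and $(\chi,m)$-subharmonic on an open set in which $\{a<b\}$ is relatively compact, then
\begin{equation}\label{eq:comp}
\int_{\{a<b\}}H_m(b)\leq\int_{\{a<b\}}H_m(a).
\end{equation}
Such functions have Laplacian bounded below, and each of their values is the essential upper limit at that point.

We recall why \eqref{eq:comp} implies (V1). Suppose that $\vp-q$ has a local maximum, equal to zero, at $x$. Subharmonicity puts the eigenvalues of $\chi+\ddbar q$ at $x$ in $\overline\Gamma$. If (V1) failed, we could take $a=q+\epsilon|z|^2-\eta$ on a coordinate ball centred at $x$, choosing $\epsilon$, the radius and $\eta>0$ small in this order. Then $\chi+\ddbar a$ is admissible, and $\{a<\vp\}$ is relatively compact and has positive measure. On this set $q-\eta<\vp\leq q$, so $\vp$ is close to $\vp(x)$ and $H_m(a)<H_m(\vp)$. This contradicts \eqref{eq:comp}. Once $\vp$ is known to be continuous, (V2) follows in the same way using $b=q-\epsilon|z|^2+\eta$.

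We now modify the equation near $Z$. Let $\zeta:\mathbf{R}\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Choose $A>0$ with $\chi+A\omega>0$ and $f(A\omega)\geq1$, and put
\[ \theta_j=\chi+A\zeta(\rho+j)\omega,\qquad F_j=\big(1-\zeta(\rho+j+1)\big)F. \]
These extend smoothly across $Z$, and they equal $\chi$ and $F$ on $\{\rho\geq1-j\}$. Moreover $|\partial_sF_j|\leq\ell$, and the conditions on $\theta_j$ and $F_j$ in \eqref{eq:A1} and \eqref{eq:A2} hold with constants independent of $j$.

Let $\gamma$ be a smooth convex function which is constant for $r\leq-j-1$ and satisfies $\gamma(r)=r$ for $r\geq-j$. On $\{\rho\leq-j\}$ we have
\[ \theta_j+\ddbar\gamma(\rho)\geq\gamma'(\rho)(\chi+\ddbar\rho)+(1-\gamma'(\rho))(\chi+A\omega), \]
and elsewhere the left side is at least $\chi+\ddbar\rho$. So this form is admissible on all of $M$, and Lemma \ref{lem:exist} applies to $\theta_j$.

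Choose uniformly bounded functions $h_j\in C^\infty(M)$ which decrease to $\vp$ on $U$. By Lemma \ref{lem:exist}(b) there are smooth solutions $\psi_j$ of
\begin{equation}\label{eq:psi}
\log f(\theta_j+\ddbar\psi_j)=\ell(\psi_j-h_j)+F_j(h_j,z).
\end{equation}

\begin{lemma}\label{lem:initial}
The functions $\psi_j$ are uniformly bounded, and converge to $\vp$ in measure.
\end{lemma}

\begin{proof}
We first show that $\psi_j\geq\vp$. For $0<\epsilon<1/2$, the function $(1-\epsilon)\vp+\epsilon\rho-\psi_j$ has a maximum at some $x\in U$. Apply (V1) with $q=(\psi_j-\epsilon\rho)/(1-\epsilon)$. By the superadditivity of $f$, at $x$ we have
\[ f(\theta_j+\ddbar\psi_j)\geq(1-\epsilon)e^{F(\vp,x)}+\zeta(\rho+j)\geq(1-\epsilon)e^{F_j(\vp,x)}. \]
The last step holds because $e^{F_j}\leq\max(e^F,1)$, and $\zeta(\rho+j)=1$ wherever $F_j\neq F$. Since $F_j(h_j,x)-F_j(\vp,x)\leq\ell(h_j-\vp)$, Equation \eqref{eq:psi} gives $\ell(\psi_j-\vp)\geq\log(1-\epsilon)$ at $x$. So the maximum is at most $C\epsilon$, and letting $\epsilon\to0$ we get $\psi_j\geq\vp$ on $U$. As $U$ is dense, this bounds $\psi_j$ from below on $M$.

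For the upper bound, fix a coordinate ball $\{|z|<1\}\Subset U$ and let $b=-\frac2\ell\log(1-|z|^2)$. At a maximum of $\psi_j-b$ in this ball,
\[ \theta_j+\ddbar\psi_j\leq\theta_j+\ddbar b\leq Ce^{\ell b}\omega. \]
By \eqref{eq:psi} it follows that $\psi_j\leq b+C$ on the ball. Since $\Delta_\omega\psi_j\geq-C$, Green's formula bounds $\int_M(\sup\psi_j-\psi_j)\omega^n$. Restricting the integral to $\{|z|<1/2\}$ gives $\sup\psi_j\leq C$.

To prove convergence, fix $\eta>0$ and let $\epsilon>0$ be small compared to $\eta$. Set
\[ b_j=(1-\epsilon)\psi_j+\epsilon\rho-\eta,\qquad E_j=\{x\in U:\vp(x)<b_j(x)\}. \]
All the $E_j$ lie in the compact set $E=\{\rho\geq-C/\epsilon\}$. For large $j$ we have $\theta_j=\chi$ and $F_j=F$ near $E$, so $\chi+\ddbar b_j$ is admissible there. On $E_j$ we have $\psi_j-\vp\geq\eta-C\epsilon$, and hence
\begin{equation}\label{eq:bj}
\begin{aligned}
\log f(\chi+\ddbar b_j)&\geq\log(1-\epsilon)+\ell(\psi_j-h_j)+F(h_j,z)\\
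&\geq F(\vp,z)+\frac{\ell\eta}2-2\ell(h_j-\vp).
\end{aligned}
\end{equation}
If $\vp$ is a continuous viscosity solution, then $h_j\to\vp$ uniformly on $E$ by Dini's theorem. In that case $E_j$ is empty for large $j$, since otherwise \eqref{eq:bj} would contradict (V2) at a maximum of $b_j-\vp$. In the potential theoretic case, \eqref{eq:comp}, \eqref{eq:bj} and the inequality $e^r\geq1+r$ give
\[ \eta\int_{E_j}e^{mF(\vp,z)}\omega^n\leq4\int_E(h_j-\vp)e^{mF(\vp,z)}\omega^n\longrightarrow0. \]
In both cases the measure of $E_j$ tends to zero. Outside $E_j$ we have $0\leq\psi_j-\vp\leq\eta+\epsilon(C-\rho)$. Since $\eta$ and then $\epsilon$ can be taken arbitrarily small, the lemma follows.
\end{proof}

By Lemma \ref{lem:exist}(a) we can solve
\[ \dot u_j=\log f(\theta_j+\ddbar u_j)-F_j(u_j,z),\qquad u_j(0)=\psi_j, \]
on $[0,1]\times M$. By \eqref{eq:psi},
\[ |\dot u_j(0)|=\big|\ell(\psi_j-h_j)+F_j(h_j,z)-F_j(\psi_j,z)\big|\leq2\ell|\psi_j-h_j|\leq C. \]
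So $\dot u_j$ and $u_j$ are uniformly bounded, and Proposition \ref{prop:flow} applies with constants independent of $j$. A subsequence converges smoothly on compact subsets of $(0,1]\times U$ to a bounded admissible solution $u$ of
\[ \dot u=\log f(\chi+\ddbar u)-F(u,z). \]
Since $|u_j(t)-\psi_j|\leq Ct$, Lemma \ref{lem:initial} gives $|u(t)-\vp|\leq Ct$ almost everywhere, and hence everywhere on $U$. In particular $\vp$ is continuous on $U$, so both (V1) and (V2) hold. Also $u$ extends continuously to $t=0$ with $u(0)=\vp$.

It remains to see that $u$ does not depend on $t$. For small $\epsilon>0$ the function
\[ e^{-2\ell t}(u-\vp)-\epsilon(u-\rho) \]
has a maximum at some $(t,x)\in[0,1]\times U$. We claim that $u-\vp\leq C\epsilon$ there. We may assume that $u>\vp$ at this point, so that $t>0$. Put $\epsilon'=\epsilon e^{2\ell t}$. The time derivative at the maximum is nonnegative, which gives
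\[ (1-\epsilon')\dot u\geq2\ell(u-\vp)>0. \]
On the other hand, (V2) applied to $q=(1-\epsilon')u(t)+\epsilon'\rho$ gives
\[ F(\vp,x)\geq\log(1-\epsilon')+\log f(\chi+\ddbar u)=\log(1-\epsilon')+\dot u+F(u,x). \]
Thus $2\ell(u-\vp)\leq\dot u\leq\ell(u-\vp)+C\epsilon$, which proves the claim. The maximum is therefore at most $C\epsilon$, and letting $\epsilon\to0$ we find $u\leq\vp$.

For the reverse inequality we maximise
\[ e^{-2\ell t}(\vp-u)-\epsilon(\vp-\rho). \]
If $\vp>u$ at the maximum point, then $t>0$ and $-\dot u\geq2\ell(\vp-u)$. Applying (V1) to $q=(u(t)-\epsilon'\rho)/(1-\epsilon')$ gives
\[ \dot u+F(u,x)\geq\log(1-\epsilon')+F(\vp,x). \]
Hence $2\ell(\vp-u)\leq\ell(\vp-u)+C\epsilon$, and as before we conclude that $\vp\leq u$.

So $\vp=u(1)$ on $U$, and this function is smooth. This proves Theorem \ref{thm:general}, and with it Theorem \ref{thm:main}.

\end{document}
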